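\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\newcommand{\qed}{\hspace*{\fill}$\Box$\par\medskip}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\roof}{\operatorname{roof}}
\newcommand{\Rm}{\operatorname{Rm}}

\begin{document}

\title{Double Points and Horospheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
There is a constant $\gamma>0$ such that a surface of degree $d$ in
$\PP_3(\mathbb C)$ with only rational double points has total Milnor number
at most $(\frac23-\gamma)d^3$. This lowers the leading term given by
Miyaoka's inequality and by Hodge theory. In particular, for large $j$
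Miyaoka's bound for the number of singularities $A_j$ is not asymptotically
sharp. We deduce this from an improved bound for the number of
$(-2)$-curves on regular surfaces of general type.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

In this note we improve the leading term of the classical upper bounds for
rational double points on surfaces in $\PP_3$.

A rational double point is a quotient singularity $\mathbb C^2/G$ with
$G\subset SU(2)$ finite. Its Milnor number counts the $(-2)$-curves in its
minimal resolution. Let $Y$ be a projective surface with $K_Y$ ample, whose
singularities are rational double points $P_1,\dots,P_n$ with groups $G_\nu$
and Milnor numbers $\mu_\nu$. Let $X\to Y$ be the minimal resolution and put
$\mu=\sum\mu_\nu$. Miyaoka [M] proved in 1984 that
$$\sum_\nu\Bigl(\mu_\nu+1-\frac1{|G_\nu|}\Bigr)\le e(X)-\frac13K_X^2 .$$
For $Y\subset\PP_3$ of degree $d$ the right hand side is $\frac23d(d-1)^2$.
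Hodge theory gives $\mu<h^{1,1}(X)=\frac13(2d^3-6d^2+7d)$, with the same
leading term.

Barth and Rams [BR] point out that nothing better than the bounds of Miyaoka
and Varchenko [V] seems to be available, even for three-divisible sets of
cusps. For singularities $A_j$, with $j$ fixed and $d$ large, Miyaoka's bound
is the stronger of the two. Labs [L] compares it with his examples. The
coefficients of $d^3$ are
$$\begin{array}{c|c|c}
 & \mbox{examples in [L]} & \mbox{bound in [M]}\\ \hline
\rule{0pt}{16pt}\mbox{number of points }A_j &
 \frac{3j+2}{6j(j+1)} & \frac23\cdot\frac{j+1}{j(j+2)}\\[5pt]
\mu,\mbox{ as }j\to\infty & \frac12 & \frac23
\end{array}$$
There is recent progress in small degree. For instance a quintic can have 18
cusps [BoR], but not 20 [BRR]. To our knowledge, however, no entry in the last
column has been lowered.

Here we show that for every $s<3$ there is a $\gamma(s)>0$ with
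$$\mu\le e(X)-\Bigl(\frac13+\gamma(s)\Bigr)K_X^2
\qquad\mbox{whenever }q(X)=0\mbox{ and }K_X^2\le s\cdot e(X)$$
(theorem 4.1). For surfaces in $\PP_3$ this gives
$\mu\le(\frac23-\gamma)d^3$, which beats Miyaoka's coefficient for all but
finitely many $j$ (theorem 4.2). The proof is by compactness and gives no
numerical value for $\gamma$. It does not improve the bounds for nodes or for
ordinary cusps.

The idea is as follows. If $\mu$ is close to the classical bound, then $Y$ has
few singular points, and its K\"ahler--Einstein metric is almost complex
hyperbolic on most of the volume. We enclose the exceptional curves in a
domain $W\subset X$ of small volume, bounded mainly by pieces of horospheres.
The Gauss--Bonnet formula shows that $b_2(W)$ is about $\mu$. The
$\eta$-invariant of the horospheres has a favourable sign, and so the
signature formula shows that $b_2(W)$ is at least about $\frac43\mu$. Hence
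$\mu$ is small.

The differential geometric proof of Miyaoka's inequality is due to Kobayashi
[K]. Our treatment of collapsed regions is that of Cheeger, Gromov and Tian
[CG1, CG2, CT]. From Ab\'ert and Biringer [AB] we take Benjamini--Schramm
limits of manifolds, their marking by Poisson processes, and the principle
that in such a limit a region of infinite volume has no compact core. The
signature defects of torus bundles are classical, see [A].

\medskip
{\em Notations and conventions:} We work over $\mathbb C$. We write $e$,
$\sigma$ and $b$ for the Euler number, the signature and the sum of the Betti
numbers. The letter $C$ stands for varying absolute constants, and $C(\eps)$
for constants depending only on $\eps$. {\em Bounded curvature} means absolute
bounds for the curvature and a fixed, large number of its derivatives.
{\em Bounded geometry} includes in addition a lower bound for the injectivity
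radius. For a hypersurface it also includes the corresponding bounds for the
second fundamental form $II$ and for the width of a collar.

\section{Three-manifolds}

\subsection{Cutting and pasting}

For a compact oriented Riemannian 4-manifold $W$ the formulas of
Gauss--Bonnet and of Atiyah--Patodi--Singer [APS] read
\begin{equation}\label{aps}
e(W)=\int_W\mathcal E+\int_{\partial W}T_1,\qquad
\sigma(W)=\int_W\mathcal L+\int_{\partial W}T_2-\eta(\partial W).
\end{equation}
Here $|\mathcal E|,|\mathcal L|\le C|\Rm|^2$ and
$|T_1|,|T_2|\le C(|II|^3+|II|\,|\Rm|)$. The number $\eta(\Sigma)$ is a
conformal invariant of the closed oriented 3-manifold $\Sigma$. By [CG1],
$$|\eta(\Sigma)|\le C\vol(\Sigma)\quad\mbox{if $\Sigma$ has bounded geometry.}$$
The Betti numbers of a compact manifold of bounded geometry are bounded by its
volume in the same way.

We need a relative form of the chopping theorem in [CG2].

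\begin{lemm}
Let $M_0$ be a compact subset of a Riemannian manifold of dimension $3$ or
$4$, which has bounded geometry within distance $10$ of the frontier of $M_0$.
Let $A$ be a subset of this frontier. Assume that in the unit ball around each
frontier point not in $A$, the set $M_0$ is one side of a hypersurface of
bounded geometry. Then there is a compact domain $M$ with boundary of bounded
geometry, which agrees with $M_0$ outside the $1$-neighbourhood of $A$.
\end{lemm}

Proof. Compose the signed distance from the frontier with a smooth function
which rises from $0$ to $1$ on a small fixed interval around $0$, and has
value $\frac12$ and positive derivative at $0$. Multiply by a cut-off function
which is $0$ on the $\frac14$-neighbourhood of $A$ and $1$ outside the
$\frac12$-neighbourhood. The product $F$ has bounded derivatives. Outside the
latter neighbourhood we have $\{F\ge\frac12\}=M_0$, and $|F-\frac12|+|dF|$ is
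bounded below.

Cover this neighbourhood by balls of radius $\frac1{10}$. Divide them into a
bounded number of classes, such that the doubled balls in one class are
disjoint. On each doubled ball of the first class add to $F$ a small multiple
of a bump function which equals $1$ on the ball. By Sard's theorem we can
achieve $|F-\frac12|+|dF|>0$ on the closed ball. By Arzel\`a--Ascoli we can
achieve a uniform lower bound. Treat the other classes in turn, with
perturbations so small that the earlier bounds survive. Put
$M=\{F\ge\frac12\}$. \qed

\begin{lemm}
Let $N_1,N_2,N_3$ be compact oriented Riemannian $3$-manifolds with the same
boundary $S$, which are products near $S$. Then
$$|\eta(N_1\cup-N_2)+\eta(N_2\cup-N_3)+\eta(N_3\cup-N_1)|\le b_1(S).$$
\end{lemm}

Proof. Attach the three manifolds $N_j\times[0,1]$ to alternate sides of
$S\times(\mbox{hexagon})$. The result is locally a Riemannian product, so
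$\mathcal L=0$. It is bounded by the three closed manifolds, up to inserted
product collars, which do not change $\eta$. By Wall's theorem [W] its
signature is that of a form on a subquotient of $H_1(S,\R)$. Now apply
(\ref{aps}). \qed

\begin{lemm}
Let $\Sigma,\Sigma'$ be closed oriented $3$-manifolds of bounded geometry.
Assume there is an orientation preserving isometry between open subsets of
$\Sigma$ and $\Sigma'$, whose complements are covered by $k$ unit balls. Then
$$|\eta(\Sigma)-\eta(\Sigma')|+|b(\Sigma)-b(\Sigma')|\le Ck.$$
\end{lemm}

Proof. Apply lemma 1.1 to the set of points at distance $\ge3$ from the
complement, with $A$ its whole frontier. We get $\Sigma=N_1\cup-N_2$ and
$\Sigma'=N_1\cup-N_3$. Here $N_2$, $N_3$ and $S=\partial N_1$ have bounded
geometry and volume $\le Ck$. The Mayer--Vietoris sequence gives the assertion
on $b$. Deforming the metrics into products near $S$ changes $\eta$ by at most
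$Ck$, by (\ref{aps}). Since $|\eta(N_2\cup-N_3)|\le Ck$, lemma 1.2 gives the
assertion on $\eta$. \qed

\subsection{Torus bundles}

We write the complex hyperbolic plane as $\R^4$ with the metric
\begin{equation}\label{ball}
d\rho^2+e^{-2\rho}(dx^2+dy^2)+e^{-4\rho}(dt-2y\,dx)^2 .
\end{equation}
The level sets of $\rho$ are horospheres. They are preserved by the Heisenberg
group, acting by
$$(x,y,t)\mapsto(x+x_0,\;y+y_0,\;t+t_0+2y_0x),$$
and by the rotations of the $(x,y)$-plane which fix $t-xy$. The dilations
$(\rho,x,y,t)\mapsto(\rho+\log\lambda,\lambda x,\lambda y,\lambda^2t)$ are
isometries too. We always orient a horosphere as the boundary of the horoball
$\rho\ge\mbox{const}$.

Let $\Lambda$ be a lattice in the $(x,t)$-plane with two positively oriented
bases $\mathbf b_0$ and $\mathbf b_1=\mathbf b_0A$, where $A\in SL_2(\Z)$.
Glue the ends of $(\R^2/\Lambda)\times[y_0,y_1]$ such that $\mathbf b_0$ at
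$y_0$ corresponds to $\mathbf b_1$ at $y_1$. We obtain an oriented torus
bundle $\Sigma_A$. Let $U$ be the matrix of the base change
$(u,w)\mapsto(u,w-u)$.

For example, divide the horosphere $\rho=0$ by the Heisenberg lattice
generated by $(L,0,0)$, $(0,L,0)$ and $(0,0,\eps)$, where $m=2L^2/\eps$ is an
integer. This is a nilmanifold of degree $m$. Taking $u=(0,\eps)$ and
$w=(-L,0)$ we see that it is $\Sigma_{U^m}$.

\begin{lemm}
There is a function $h:SL_2(\Z)\to\R$ with the following properties.

\noindent{\bf a)} Let $\Sigma_A$ carry a metric $dy^2+g_y$ with $g_y$
translation invariant, such that the first two $y$-derivatives of $g_y$ are
bounded with respect to $g_y$. Then
$|\eta(\Sigma_A)+h(A)|\le C\vol(\Sigma_A)$.

\noindent{\bf b)} $|h(AB)-h(A)-h(B)|\le C$ and $|h(A)|\le C\|A\|$.

\noindent{\bf c)} $|h(U^m)-m/3|\le C$ for all $m\in\Z$.
\end{lemm}

Proof. a) Take any metric on $\Sigma_A$ which is invariant under translations
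along the fibres, and shrink the fibres by the factor $e^{-s}$. These metrics
form a metric on $\Sigma_A\times[0,\infty)$ with finite volume and $|\Rm|$
bounded. By (\ref{aps}), $-\eta$ has a limit $h(A)$ for $s\to\infty$, and the
estimate holds. Two invariant metrics can be joined linearly. Under shrinking,
the resulting cobordism keeps $|\Rm|$ bounded while its volume tends to $0$.
So the limit depends only on $A$.

b) The manifolds $\Sigma_{AB}$ and $\Sigma_A\sqcup\Sigma_B$ arise from the
same two cylinders by different gluings. Apply lemma 1.2, where the third
closed manifold is a flat torus. For the second inequality use the Euclidean
algorithm to write $A$ as a product of at most $C\|A\|$ standard generators.

c) By b) we have $h(U^m)=\lambda m+O(1)$ for some $\lambda$. The value is
classical [A]. As the sign is essential for us, we read it off from
Hirzebruch's example [H]. This is an abelian surface blown up in $k^4$ points.
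It contains $4k^2$ disjoint elliptic curves of self-intersection $-k^2$, whose
complement is a ball quotient. The complement has $e=k^4$ and
$\sigma=-k^4+4k^2$, and on it $\mathcal L=\mathcal E/3$. Cut it off along
horospheres tending to infinity. Then (\ref{aps}) gives
$$-k^4+4k^2=\tfrac13k^4-4k^2\,h(U^{k^2}).$$
So $h(U^{k^2})=k^2/3-1$ and $\lambda=1/3$. \qed

\section{The limit}

\subsection{K\"ahler--Einstein metrics}

Let $Y$ be as in the introduction. By [K] it carries an orbifold
K\"ahler--Einstein metric, which we normalise by $\operatorname{Ric}=-6g$, as
for (\ref{ball}). Its volume is $V=\frac{\pi^2}{18}K_X^2$. With $W^-$ the
anti-self-dual Weyl tensor we have $|\Rm|^2\le C(1+|W^-|^2)$. The Chern--Weil
formulas give
\begin{equation}\label{defect}
\Delta(Y):=3e(X)-3\mu-K_X^2=\frac3{8\pi^2}\int_Y|W^-|^2
 +3\sum_\nu\Bigl(1-\frac1{|G_\nu|}\Bigr).
\end{equation}

In sections 2 and 3 we fix a sequence $Y_i$ with $\Delta(Y_i)=o(V_i)$. By
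(\ref{defect}) both the number $n_i$ of singular points and $\int|W^-|^2$ are
$o(V_i)$. Balls of radius $R$ have volume $\le C(R)$. So for fixed
$R,\beta>0$ Fubini's theorem shows that the set
$$B_i(R,\beta)=\Bigl\{p:\ B(p,R)\mbox{ contains a singular point, or }
 \int_{B(p,R)}|W^-|^2\ge\beta\Bigr\}$$
has volume $o(V_i)$.

We turn the metric into a smooth one on $X_i$ by changing it only in very
small neighbourhoods of the exceptional sets, of total volume $o(V_i)$. Over
the neighbourhood belonging to $P_\nu$ we have, up to an arbitrarily small
error,
\begin{equation}\label{local}
\int\mathcal E=\mu_\nu+1-\frac1{|G_\nu|},\qquad
\int\mathcal L=-\frac23\Bigl(\mu_\nu+1-\frac1{|G_\nu|}\Bigr).
\end{equation}
The first number is the difference between the Euler number of the resolution
and the orbifold Euler number. The second follows because the resolution does
not change $c_1^2=2e+3\sigma$.

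We use two local results of Cheeger and Tian. Here $T(E)$ denotes the
$1$-neighbourhood of $E$.
\begin{itemize}
\item[1)] If a relatively compact ball $B(p,r)$, $r\le1$, in an Einstein
4-manifold with our normalisation has $\int|\Rm|^2$ smaller than an absolute
constant, then $|\Rm|\le Cr^{-2}$ on $B(p,r/2)$ [CT, thm.~0.8]. The derivatives
of $\Rm$ are then bounded by ellipticity.
\item[2)] If a closed Riemannian 4-manifold has bounded curvature and
sufficiently small injectivity radius on $T(E)$, then there is a smooth domain
$E\subset D\subset T(E)$ with $e(D)=0$, $|II|\le C$ and
$\area(\partial D)\le C\vol(T(E)\setminus E)$. This is the equivariant
chopping of [CT, \S3], see also [Hu, appendix~A].
\end{itemize}

\begin{prop}
Choose $p\in X_i$ at random, uniformly with respect to volume. After passing
to a subsequence, the pointed manifolds $(X_i,p)$ with their complex
structures converge in law, for the smooth topology, to a random pointed
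complete complex hyperbolic surface $(N,p)$.
\end{prop}

Proof. Let $a_i(t)$ be the volume of the set of points with $\vol B(p,1)<t$.
Let $E$ be the part of this set outside $B_i(3,\beta)$. By volume comparison,
$\vol B(p,1)<C_0t$ on the $2$-neighbourhood of $E$, with $C_0>1$ absolute. So
for small $\beta$ and $t$, statement 1) bounds the curvature near $T(E)$, and
then 2) applies. On an Einstein manifold $\mathcal E$ is a positive multiple
of $|\Rm|^2$. Therefore (\ref{aps}) for $D$ gives
$$\vol(E)\le C\vol(T(E)\setminus E).$$
This is the key estimate of [CT]. It says
$a_i(t)\le C(a_i(C_0t)-a_i(t))+o(V_i)$. Hence $a(t)=\limsup a_i(t)/V_i$
satisfies $a(t)\le\frac C{C+1}\,a(C_0t)$, and $a(t)\to0$ for $t\to0$.

Let $R_i\to\infty$ and $\beta_i\to0$ so slowly that $B_i(R_i,\beta_i)$ still
has volume $o(V_i)$. Take points $p_i$ outside these sets with
$\vol B(p_i,1)\ge t$. By 1), applied to balls of a small fixed radius, the
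curvature is bounded on $B(p_i,R_i-2)$. By Cheeger--Gromov compactness a
subsequence of $(X_i,p_i)$ converges smoothly. The limit is complete,
K\"ahler--Einstein and has $W^-=0$, so it is complex hyperbolic. As
$a(t)\to0$, the laws form a tight sequence, and their limits are as
asserted. \qed

Like each $X_i$, the limit satisfies the {\em mass transport principle} [AB].
For every non-negative Borel function $f$ of a manifold with two base points,
$$\mathbb E\int_Nf(N,p,p')\,dp'=\mathbb E\int_Nf(N,p',p)\,dp'.$$

\subsection{Horns}

Let $\ell(p)$ be the length of the shortest geodesic loop at $p$. Fix a small
absolute constant $\eps_0$, less than the Margulis constant of (\ref{ball}).
The {\em thin part} of $N$ is the set $\{\ell\le\eps_0\}$. By the Margulis
lemma [BGS] its components are of two kinds. There are compact tubes around
closed geodesics, and there are parabolic components. Since the word cusp is
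already in use, we call the latter {\em horns}.

A horn belongs to a non-trivial, discrete, torsion free group $\Gamma$ of
Heisenberg translations composed with rotations. It is the quotient by
$\Gamma$ of the set of points which some $g\ne1$ in $\Gamma$ moves by at most
$\eps_0$. In a horn, $\ell$ decreases to $0$ as $\rho$ increases. We call the
horn {\em closed} if $\Gamma$ acts cocompactly on the horospheres.

\begin{lemm}
Almost surely every horn of $N$ is closed, or in suitable coordinates its
group consists of translations of the $(x,t)$-plane.
\end{lemm}

Proof. Let $\Gamma'$ be the intersection of $\Gamma$ with the Heisenberg
group. If $\Gamma'$ is not abelian, it is a lattice and the horn is closed.
Otherwise we may assume that $\Gamma'$ consists of translations in $(x,t)$. We
have to exclude $\Gamma\ne\Gamma'$. In that case $\Gamma$ contains an element
acting on the $(x,y)$-plane by a non-trivial rotation, and there are two
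possibilities.
\begin{itemize}
\item $\Gamma'$ acts trivially on this plane. Then the image of $\Gamma$ is
abelian and has a unique fixed point. So $\Gamma$ is a discrete torsion free
subgroup of $\R\times U(1)$, hence cyclic.
\item $\Gamma'$ acts non-trivially. Then all rotations are half-turns with
centres on one line. The square of a half-turn is a non-trivial translation in
$t$. So $\Gamma'$ is a lattice in the $(x,t)$-plane.
\end{itemize}
In both cases the points with $\ell=\eps_0/2$ over the fixed point, resp.\
over the line, form a compact set canonically attached to the horn.

The horn has infinite volume. This is clear if $\Gamma$ contains a translation
in $t$. Otherwise, after a dilation, a generator $g$ rotates by an irrational
multiple $\alpha$ of $2\pi$ and adds $1$ to $t-xy$. There are infinitely many
$k$ with $k\alpha$ within $2\pi/k$ of $2\pi\Z$. By (\ref{ball}), $g^k$ moves
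the points with
$$x^2+y^2\le k^2,\qquad C_1k\le e^{2\rho}\le2C_1k$$
by at most $\eps_0$, if $C_1$ is large. Modulo $\Gamma$ these sets have a
volume independent of $k$, and infinitely many of them are disjoint.

Now let each point of such a horn send out mass $1$, spread uniformly over the
$1$-neighbourhood of the compact set. The points there receive infinite mass.
By the mass transport principle the base point is almost surely not one of
them. A second application shows that almost surely these points form a null
set in $N$. So there is no such horn. \qed

\section{Boxes}

\subsection{The construction}

Let $\eps$ be much smaller than $\eps_0$. By a dilation we normalise each
closed horn such that its section $\rho=0$ has volume $\eps$. Then
$\ell\le\eps_0/10$ on this section. By lemma 2.1 the other horns can be
normalised as follows. In type II we use a translation in $y$ to make the
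second coordinate of the generator vanish.
$$\begin{array}{c|l|c}
\mbox{type}&\mbox{group $\Gamma$ in the $(x,t)$-plane}&\mbox{base coordinates}\\
\hline
\mbox{I}&\mbox{generated by }(0,\eps)&(x,y)\\
\mbox{II}&\mbox{generated by }(\eps,0)&t\\
\mbox{III}&\mbox{a lattice of covolume }\eps&y
\end{array}$$
The base coordinates map the horn to a Euclidean plane or line, its
{\em base}. They are unique up to isometries of the base.

On $\rho=0$ a vector $u=(\xi,\tau)\in\Gamma$ has at the level $y$ the length
$$|u|_y=\sqrt{\xi^2+(\tau-2y\xi)^2}.$$
In type III we call $y$ {\em admissible} if $|u|_y\ge\kappa$ for all $u\ne0$.
The number $\kappa>0$ depends on the horn. If $\Gamma$ contains a vector
$(0,\tau)\neq0$, the minimal length is periodic in $y$, and we take its
minimum. Otherwise we take $\kappa=\sqrt\eps$. Then the conditions
$|u|_y<\kappa$, for the primitive vectors $\pm u$, define disjoint bounded
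open intervals, and these cannot cover a half-line. So in both cases the
admissible $y$ are unbounded in both directions.

Let $D$ be a compact convex polygon or interval in the base, with admissible
end points in type III. The {\em box} $K$ over $D$ is the part of the horn
over $D$ with $\rho\le0$. Allowing $\rho\le1$ we get a larger set $K^+$. Both
are compact. The {\em roof} of $K$ is its part with $\rho=0$. The {\em walls}
are the points of $K^+$ over $\partial D$. In a closed horn the box is the
whole part $\rho\le0$, and it has a {\em closed roof} and no walls. A tube
counts as a box $K=K^+$ without roof or walls. In all cases
\begin{equation}\label{roof}
\area(\roof K)\le C\vol(K^+\setminus K).
\end{equation}

For a subset $A$ of a region of bounded curvature let $c(A)$ be the least
number of balls $B(p,r)$ with $r=\min(\ell(p),\eps_0)/1000$ needed to cover
$A$. For a closed 3-manifold let $\eta^+$ be the sum of the numbers
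$\max(\eta,0)$ over its components.

\begin{prop}
Let $\delta>0$, and let $K$ be a box of type {\rm I}, {\rm II} or {\rm III},
whose base $D$ contains a ball of sufficiently large radius
$L_0(\delta,\eps,\kappa)$. Then there are an open set $Q\subset\roof K$ and a
closed oriented $3$-manifold $\Sigma_K$ of bounded curvature such that:

\noindent{\bf a)} On $Q$ we have $\ell\le\eps_0/10$, and $Q$ has distance
$\ge\eps_0/10$ from the walls.

\noindent{\bf b)} $Q$ embeds isometrically into $\Sigma_K$, preserving
orientation and inducing a bijection of components. The functions $\ell$ of
$N$ and of $\Sigma_K$ are comparable on $Q$.

\noindent{\bf c)} Each of the numbers
$$c(\mbox{\rm walls}),\quad c(\roof K\setminus Q),\quad
c(\Sigma_K\setminus Q),\quad b(\Sigma_K),\quad\eta^+(\Sigma_K)$$
is at most $C\area(\roof K)+\delta\vol(K)$.
\end{prop}

Proof. Properties a) and b) will be clear from the constructions.

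{\em Type} I. Choose a large $L$ with $m=2L^2/\eps\in\Z$, and a square grid of
mesh $L$ in the base. Let $Q$ be the part of the roof over the open squares in
$D$ at distance $\ge1$ from $\partial D$. The part over one square embeds into
the nilmanifold $\Sigma_{U^m}$, with two tori as complement. Let $\Sigma_K$ be
the disjoint union of these nilmanifolds. Since $m>0$, lemma 1.4 gives
$\eta\le C+C\eps L^2$ for each of them, and $\eps L^2$ is the area of the roof
over a square. So all five numbers are at most
$$C\area(\roof K)+C(\eps)\bigl(|D|/L+L\,|\partial D|\bigr).$$
We have $\vol(K)\ge\eps|D|$, and by convexity $|\partial D|\le2|D|/L_0$. Now
choose first $L$ and then $L_0$.

{\em Type} II. Let $D=[0,L]$ and $y_0=\eps_0/(100\eps)$. The roof has area
$\ge L/C$. Let $Q$ be its part $|y|<y_0$, with a margin of width $C(\eps)$
removed at $t=0$ and $t=L$. The walls and the margins have $c\le C(\eps)$. On
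the rest of the roof $\ell\ge\eps_0/C$, so there $c\le CL$.

Let $\Lambda$ be generated by $u=(\eps,0)$ and $w=(0,L)$. Then $Q$ embeds into
$(\R^2/\Lambda)\times[-y_0,y_0]$. At the two ends $u$ has the same length,
about $\eps_0/50$, and
$$\frac{|\langle u,w\rangle|}{|u|^2}=\frac{2y_0L}{\eps(1+4y_0^2)}\le CL .$$
At each end subtract from $w$ a multiple of $u$ which makes this quotient at
most $\frac12$. In these two bases the metrics of the end tori differ by a
bounded factor. Join them by a collar of bounded length. It has
$\ell\ge\eps_0/C$ and $c\le CL$. We obtain $\Sigma_K=\Sigma_{U^m}$ with
$|m|\le CL$, and $|\eta|\le CL$ by lemma 1.4. So for large $L$ all five
numbers are at most $C\area(\roof K)$.

{\em Type} III. Let $D=[0,L]$, and let $Q$ be the part of the roof over
$(1,L-1)$. In this case we write $C'$ for constants depending on $\eps$ and
$\kappa$. Since $0$ and $L$ are admissible, $\Gamma$ has positively oriented
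bases $\mathbf b_0,\mathbf b_1$ whose vectors have length $\le C'$ at $y=0$,
resp.\ $y=L$. Join the two ends of the roof by a collar of length $\le C'$,
matching these bases. This gives $\Sigma_K=\Sigma_A$ with
$\mathbf b_1=\mathbf b_0A$. The first four numbers are $\le C'$, and
$\vol(K)\ge\eps L$. By lemma 1.4 a) it suffices to show
\begin{equation}\label{twist}
h(A)\ge-C'\sqrt{\vol(K)} .
\end{equation}

By Minkowski's theorem there is a primitive $u=(\xi,\tau_0)\in\Gamma$ with
$|\xi|\le\sqrt{\eps/L}$ and $|\tau_0|\le\sqrt{\eps L}$. Put
$\tau_1=\tau_0-2L\xi$. At both ends the length of $u$ lies between $\kappa$
and $C'\sqrt L$. Complete $u$ to positively oriented bases $(u,w_0)$ and
$(u,w_1)$, with $|\langle u,w_j\rangle|\le\frac12|u|^2$ at $y=0$, resp.\
$y=L$. The $w_j$ have length $\le C'\sqrt L$ there. If $w_1=w_0-mu$, then
$$A=B_0\,U^mB_1\qquad\mbox{with}\quad\|B_0\|,\|B_1\|\le C'\sqrt L .$$
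So $h(A)\ge m/3-C'\sqrt L$ by lemma 1.4 b) and c).

Up to an error $\le1$, the number $m$ is the increase of
$\langle u,w_0\rangle_y/|u|_y^2$ from $y=0$ to $y=L$. This increase is
$$\frac{2\eps L\,(\tau_0\tau_1-\xi^2)}{|u|_0^2\;|u|_L^2}
=\frac\eps\xi\Bigl(\frac{\tau_1}{|u|_L^2}-\frac{\tau_0}{|u|_0^2}\Bigr),$$
where the second form requires $\xi\ne0$. For large $L$ we have
$|\tau_0|,|\tau_1|>\kappa/2>|\xi|$. So if $\tau_0\tau_1>0$, then $m\ge-1$ and
(\ref{twist}) follows.

If $\tau_0\tau_1<0$, the second form gives $|m|\le C'/|\xi|$. But in this case
the box is large. Indeed $\tau_0-2y_*\xi=0$ for some $y_*\in(0,L)$. By
(\ref{ball}), $u$ moves the points with $|y-y_*|\le1$ and
$C|\xi|\le e^{2\rho}\le1$ by at most $\eps_0$. Hence
$\vol(K)\ge\eps/(C\xi^2)$, and $|m|\le C'\sqrt{\vol(K)}$. This proves
(\ref{twist}). \qed

\subsection{Boxes on the surfaces}

Fix an absolute curvature bound which (\ref{ball}) satisfies strictly. Call
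$p\in X_i$ {\em regular}, if $B(p,1)$ satisfies this bound and avoids the
neighbourhoods of the exceptional sets. By section 2.1 the $1$-neighbourhood
of the set of non-regular points has volume $o(V_i)$.

\begin{prop}
Let $\delta>0$. For large $i$, after a perturbation of the metric which tends
to zero uniformly with its derivatives, $X_i$ contains disjoint isometric
copies of finitely many sets $K^+$ such that:

\noindent{\bf a)} Each $K$ is a tube, or the box of a closed horn, or a box as
in prop.~3.1. The $\eta$-invariants of the closed roofs are bounded
independently of $i$.

\noindent{\bf b)} The embeddings extend to the $2$-neighbourhoods, where they
preserve the metric and the complex structure up to a uniform error $o(1)$.

\noindent{\bf c)} Let $\Theta_i$ be the union of the sets $K^+$, the
non-regular points and the points with $\ell\le\eps_0$. Then
$\vol(\Theta_i\setminus\bigcup K)\le\delta V_i+o(V_i)$.
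\end{prop}

Proof. Let $\theta$ be the probability that the base point of $N$ lies in the
thin part.

{\em Step 1: Boxes on the limit.} As $\eps\to0$, the level $\rho=0$ rises to
infinity in every horn. Fix $\eps$ such that the base point lies in a horn and
above this level with probability $<\delta/4$.

Let $\Pi$ be a Poisson process of intensity $1$ on $N$, whose points carry
independent marks, uniform in $[0,1]$. In a horn of type I, II or III take the
points of $\Pi$ with $\rho>0$ and mark $<\lambda$. Their projections form a
homogeneous Poisson process on the base, of finite intensity proportional to
$\lambda$. In each Voronoi cell let $D$ be the set of points at distance
$\ge1$ from the boundary. In type III pass to the largest subinterval with
admissible end points. Keep the box over $D$ if it is large enough for
prop.~3.1. Keep also all tubes and all boxes of closed horns.

As $\lambda\to0$, a given point of a base lies in one of the retained sets $D$
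with probability tending to $1$. Fix $\lambda$ such that the base point of $N$
lies in a box with probability $>\theta-\delta/2$. The sets $K^+$ are disjoint
and locally finite. They depend measurably on $(N,\Pi)$, and not on the base
point.

{\em Step 2: A compact family.} Attach each box to the nearest point of $\Pi$,
breaking ties by the marks. For $\pi\in\Pi$ let $K(\pi)$ be the union of the
boxes attached to $\pi$ with $K^+\subset B(\pi,R)$, and define $K^+(\pi)$
accordingly. Let $\nu$ be the law of $(N,\Pi\cup\{p\},p)$, where the base
point $p$ also gets a random mark. By the Mecke formula for Poisson processes
and the mass transport principle, $\int\vol K(p)\,d\nu$ is the probability
that the base point lies in some $K(\pi)$. Fix $R$ such that this is still
$>\theta-\delta/2$.

We say that such triples converge, if the pointed manifolds converge smoothly
and the marked sets converge point by point. By Lusin's theorem there is a
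compact set $\mathcal K$ of triples with
$$\int_{\mathcal K}\vol K(p)\,d\nu>\theta-\delta,$$
on which the compact sets $K(p)$, $K^+(p)$ and their volumes vary
continuously, and on which the $\eta$-invariants of the closed roofs are
bounded.

{\em Step 3: Transfer to $X_i$.} Take marked Poisson processes $\Pi_i$ on
$X_i$. By prop.~2.1 the corresponding laws $\nu_i$ converge to $\nu$. Select
the points $\pi\in\Pi_i$ for which $(X_i,\Pi_i,\pi)$ has distance $<\beta_i$
from $\mathcal K$, in some metric for the topology above. Here $\beta_i\to0$
slowly. For each selected point, a nearest triple in $\mathcal K$ provides an
almost isometric chart of large radius around $\pi$, and with it a copy of
$K^+(p)$ in $X_i$.

For large $i$ the copies belonging to different points have a distance bounded
away from $0$. Otherwise there are selected points $\pi_i\ne\pi_i'$ whose
copies approach each other. Along a subsequence the two triples converge to
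members $(N,\Pi,\pi)$ and $(N,\Pi,\pi')$ of $\mathcal K$, with the same
$(N,\Pi)$ and $\pi\ne\pi'$. By continuity on $\mathcal K$ the copies converge
to $K^+(\pi)$ and $K^+(\pi')$. But these compact sets are disjoint.

So we can perturb the metric, with cut-off functions, to make all copies
isometric. This gives a) and b). By the Mecke formula and $\nu_i\to\nu$, the
expected total volume of the boxes $K$ in $X_i$ is at least
$(\theta-\delta)V_i-o(V_i)$. Choose a sample $\Pi_i$ which achieves this.
On $\Theta_i$ we have $\ell\le\eps_0+o(1)$, apart from the non-regular points.
So $\vol(\Theta_i)\le\theta V_i+o(V_i)$ by prop.~2.1, and c) follows. \qed

\section{Bounds}

\subsection{Regular surfaces}

Everything rests on

\begin{prop}
Let $Y_i$ be surfaces with only rational double points, ample canonical class
and $q=0$. If $\Delta(Y_i)=o(K_{Y_i}^2)$, then $\mu(Y_i)=o(K_{Y_i}^2)$.
\end{prop}

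Before proving it we deduce our main theorem.

\begin{theo}
For each $s$ with $0<s<3$ there is a number $\gamma(s)>0$ with the following
property. A minimal surface $X$ of general type with $q(X)=0$ and
$K_X^2\le s\cdot e(X)$ contains at most
$$e(X)-\Bigl(\frac13+\gamma(s)\Bigr)K_X^2$$
smooth rational curves of self-intersection $-2$.
\end{theo}

Proof. These are the curves contracted by the map onto the canonical model
$Y$. If the assertion is false, there is a sequence of such surfaces with
$\Delta/K^2\to0$. By prop.~4.1 also $\mu/K^2\to0$. This contradicts
$$\Delta+3\mu=3e(X)-K^2\ge\Bigl(\frac3s-1\Bigr)K^2 .$$ \qed

Proof of prop.~4.1. It suffices to treat a subsequence as in prop.~2.1. Fix
$\delta>0$ and take the boxes of prop.~3.2. We drop the index $i$. We call a
quantity {\em small}, if it is at most $C\delta V+o(V)$ with $C$ independent
of $\delta$. We have to show that $\mu$ is small.

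By (\ref{roof}) and prop.~3.2 c) the total area of the roofs is small. As the
boxes are disjoint, each of the five numbers in prop.~3.1 c), summed over the
boxes, is small too.

\medskip
{\em Step 1: The domain $W$.} Let $G$ be the compact set of regular points
with $\ell\ge\eps_0/2$, and put
$$M_0=G\cup\bigcup K .$$
Its complement lies in $\Theta\setminus\bigcup K$, so it has small volume. Near
the regular points choose a smooth function $r$ between
$\min(\ell,\eps_0)/2000$ and $\min(\ell,\eps_0)/1000$ with
$|\nabla^kr|\le C(k)\,r^{1-k}$. There the metric $\hat g=r^{-2}g$ has bounded
geometry. Up to a constant factor, $c$ counts unit balls of $\hat g$.

Near a roof point with $\ell<\eps_0/4$, at $\hat g$-distance $\ge10$ from the
walls, $M_0$ is just the lower side of the roof. Let $A$ consist of all other
frontier points of $M_0$. We claim that $c(A)$ is small.

The frontier of a box consists of walls, roof, and points with
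$\ell=\eps_0+o(1)$. The latter are interior to $G$. The points of $A$ on walls
and roofs are accounted for by prop.~3.1 a) and c). There remain the frontier
points $p$ of $G$ which are not interior to a box. For them the ball
$B(p,r(p))$ has volume $\ge1/C$, and there are three possibilities:
\begin{itemize}
\item The point $p$ is a limit of non-regular points. These balls lie in a set
of volume $o(V)$.
\item We have $\ell(p)=\eps_0/2$ and the ball meets no box. Then it lies in
$\Theta\setminus\bigcup K$.
\item We have $\ell(p)=\eps_0/2$ and the ball meets the frontier of a box $K$.
Then it meets the walls or $\roof K\setminus Q$.
\end{itemize}
In each case the number of disjoint such balls is small. This proves the
claim.

Apply lemma 1.1 to $M_0$ and $A$ in the metric $\hat g$. We get a domain $M$
whose boundary contains all sets $Q$ and all closed roofs. The rest of
$\partial M$ is covered by a small number of unit balls of $\hat g$. Let $W$
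be the union of those components of $\overline{X\setminus M}$ which contain
exceptional curves. It has small volume and at most $n=o(V)$ components. It
contains the neighbourhoods of all exceptional sets. Along the roofs it lies
on the side of the horoballs.

\medskip
{\em Step 2: Each component of $W$ has at most one closed roof in its
boundary.} Suppose there are two. Since $b_1(X)=0$, each of them separates
$X$. So together they bound a connected domain in $X$, which contains our
component and lies on the horoball side of both. Horoballs are strictly
pseudoconvex, and by prop.~3.2 b) so is this domain for large $i$. But a
compact connected strictly pseudoconvex domain in a complex surface has
connected boundary [KR].

So $\partial W$ contains at most $n$ closed roofs. By prop.~3.2 a) they
contribute $o(V)$ to $\eta(\partial W)$. Being covered by nilmanifolds, they
also contribute $o(V)$ to $b(\partial W)$.

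\medskip
{\em Step 3: The numbers $b(\partial W)$ and $\max(\eta(\partial W),0)$ are
small.} Let $\Sigma$ be $\partial W$ without the closed roofs. Each component
of a set $Q$ lies in $\Sigma$ or is disjoint from it. For those in $\Sigma$
take the corresponding components of the manifolds $\Sigma_K$, and let
$\Sigma'$ be their disjoint union.

Rescale $\Sigma'$ conformally to bounded geometry, as in step 1. By
prop.~3.1 b) we can use the same function $r$ on the sets $Q$, except near
their frontiers. The rescaling does not change $\eta$. Now $\Sigma$ and
$\Sigma'$ are isometric, with their orientations, outside a small number of
unit balls. By lemma 1.3 their invariants $b$ and $\eta$ differ by a small
amount. And $b(\Sigma')$ and $\eta^+(\Sigma')$ are small by prop.~3.1 c).

\medskip
{\em Step 4: Two computations of $b_2(W)$.} We apply (\ref{aps}) to $W$ with
the metric $g$. On the roofs $|II|\le C$, and on the rest of the boundary
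$|II|\le C/r$. So the boundary integrals are small in absolute value. Outside
the neighbourhoods of the exceptional sets,
$$\int|\Rm|^2\le C\vol(W)+C\int_Y|W^-|^2+o(V)$$
is small. Together with (\ref{local}), $n=o(V)$ and step 3 this gives a small
number $E$ with
$$e(W)\le\mu+E,\qquad\sigma(W)\ge-\tfrac23\mu-E,\qquad b(\partial W)\le E .$$
The exceptional curves span a negative definite subspace of $H_2(W,\R)$ of
dimension $\mu$. Hence
$$b_2(W)\ge b_2^+(W)+b_2^-(W)=\sigma(W)+2b_2^-(W)\ge\tfrac43\mu-E .$$
On the other hand $H_1(X,\R)=0$. So by Mayer--Vietoris
$H_1(\partial W,\R)\to H_1(W,\R)$ is onto, and $b_1(W)\le E$. By duality
$b_3(W)=b_1(W,\partial W)\le b_1(W)+b_0(\partial W)\le2E$. Hence
$$b_2(W)\le e(W)+b_1(W)+b_3(W)\le\mu+4E .$$
The two estimates give $\mu\le15E$. So $\limsup\mu/V\le C\delta$ for every
$\delta>0$. \qed

\subsection{Surfaces in $\PP_3$}

\begin{theo}
There is a constant $\gamma>0$ such that every surface $Y\subset\PP_3$ of
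degree $d\ge5$ with only rational double points has
$$\mu(Y)\le\Bigl(\frac23-\gamma\Bigr)d^3 .$$
In particular:

\noindent{\bf a)} $Y$ has at most $(\frac23-\gamma)d^3/j$ singularities $A_j$.
For every $j$ with $j+2>2/(3\gamma)$ the coefficient of $d^3$ is smaller than
in Miyaoka's bound.

\noindent{\bf b)} The exceptional curves span a subspace of codimension at
least $\gamma d^3-2d^2$ in $H^{1,1}(X)$.
\end{theo}

Proof. The minimal resolution has
$$q=0,\qquad K^2=d(d-4)^2,\qquad e=d^3-4d^2+6d\ge K^2 .$$
Theorem 4.1 with $s=1$ gives
$$\mu\le\tfrac23\,d(d-1)^2-\gamma(1)\,d(d-4)^2 .$$
Since $d-4\ge d/5$, we can take $\gamma=\gamma(1)/25$. Assertions a) and b)
follow by comparison with the formulas in the introduction. \qed

For double planes the analogue of b) is false. The curve
$x^{2m}+y^{2m}+z^{2m}=2(x^my^m+y^mz^m+z^mx^m)$ has $3m$ singularities
$A_{m-1}$. The double plane branched over it has $\mu=3m(m-1)=h^{1,1}-2$, cf.\
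[P]. What is special about surfaces in $\PP_3$ is that the bound from Hodge
theory and Miyaoka's bound have the same leading term.

\end{document}
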